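\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\newcommand{\Park}{\mathrm{Park}}
\newcommand{\NC}{^{\rm NC}}
\newcommand{\NN}{^{\rm NN}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\bw}{\mathbf w}
\newcommand{\TT}{\mathsf T}
\newcommand{\alc}{\mathcal A}

\title[A case-free bijection between NC and NN partitions]
{A case-free type-preserving bijection between noncrossing and nonnesting partitions for all Weyl groups}
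\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a type-preserving bijection between the noncrossing and the nonnesting partitions of any Weyl group, at every Fuss level. Neither the construction nor the proof uses the classification. The method also proves the intermediate and generic strong parking conjectures of Armstrong, Reiner and Rhoades for all irreducible real reflection groups. We show that their strong conjecture is false.
\end{abstract}

\maketitle

\section{Introduction and background}

An irreducible Weyl group $W$ with degrees $d_1,\ldots,d_n$ and Coxeter number $h$ has two families of partitions counted by $\prod_i(h+d_i)/d_i$:
\begin{itemize}
\item the {\em noncrossing partitions} $NC(W)$ of Bessis \cite{BessisDual} and Brady and Watt \cite{BW}, which are the elements below a Coxeter element in absolute order;
\item the {\em nonnesting partitions} $NN(W)$ of Postnikov \cite[Remark 2]{Reiner}, which are the antichains of the root poset.
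\end{itemize}
A partition of either kind determines an intersection of reflecting hyperplanes, whose $W$-orbit is called its {\em type}.

Athanasiadis \cite{AthNCNN} gave a type-preserving bijection for the symmetric groups, and Athanasiadis and Reiner \cite{AthRein} checked case by case that the two families are always equidistributed by type. Fink and Iriarte Giraldo \cite{FI} found type-preserving bijections for the classical groups, and Kim \cite{Kim} later gave another construction for them. These bijections rely on set partition diagrams, which the exceptional groups lack. A case-free bijective proof for all Weyl groups is singled out in \cite{FI} as the main open problem.

We give such a proof (Theorem~\ref{th:main}). Our bijection preserves type, works for every Fuss parameter $m$, and lifts to a $W$-equivariant bijection of parking functions. We realise the parking functions of each kind as the solutions of $n$ polynomial equations of degree $mh+1$, deform one system into the other, and follow the solutions. No enumeration of noncrossing partitions or of their chains is assumed. The bijection is geometric: we do not obtain a rule on diagrams, and we do not claim that it agrees with that of \cite{FI} for the classical groups.

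Two earlier results come closest. Armstrong, Stump and Thomas \cite{AST} described a bijection uniformly for all Weyl groups. Its verification is case by case, and it does not preserve type, already in $A_2$. Douvropoulos and Josuat-Verg\`es \cite{DJV} gave a case-free proof of the enumeration by type, for all $m$, by comparing recursions; this does not supply a bijection. Our starting point is the Main Conjecture of Armstrong, Reiner and Rhoades \cite{ARR}, which predicts that noncrossing parking functions are the fixed points of a polynomial map. Its intermediate version was known for the infinite families \cite{ARR,RhFuss,RhEv}. We prove it for all irreducible real reflection groups (Theorem~\ref{th:park}) and disprove the strong version (Example~\ref{ex:strong}).

The rest of this section recalls partitions (\S\ref{ssec:uniform}), parking functions (\S\ref{ssec:parking}) and a form of B\'ezout's theorem (\S\ref{ssec:split}). Section~\ref{sec:bij} states the bijection, treats its two ends in turn, and then joins them.

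\subsection{Uniform noncrossing and nonnesting partitions}\label{ssec:uniform}

Let $W$ be an irreducible finite real reflection group of rank $n$, acting on the complexification $V$ of its reflection representation $V_{\mathbb R}$. Reducible groups can be treated one factor at a time. We fix an integer $m\ge1$ and put
$$p=mh+1.$$
Roots $\alpha\in\Phi$ are regarded as linear forms on $V$. The simple roots are $\alpha_1,\ldots,\alpha_n$, with reflections $s_1,\ldots,s_n$. A {\em flat} $X$ is an intersection of reflecting hyperplanes. Its pointwise stabiliser $W_X$ is generated by reflections and has fixed space $X$. If $X(x)$ denotes the smallest flat containing $x\in V$, then the stabiliser of $x$ is $W_{X(x)}$. We call $x$ {\em regular} if $X(x)=V$. The fixed space $\Fix(w)$ of $w\in W$ is a flat, and its codimension is the reflection length $l_T(w)$ \cite{Carter}.

Fix a Coxeter element $c$ and let $\zeta=\exp(2\pi\ii/h)$. We use the following case-free facts \cite[Chapter 3]{Humphreys}. The degrees satisfy $2=d_1\le\cdots\le d_n=h$, only $d_n$ equals $h$, and $2|\Phi^+|=nh$. We have $\Fix(c)=0$, and the $\zeta$-eigenspace of $c$ is a line spanned by a regular vector $v$. We fix $v$ throughout.

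Let $f=(f_1,\ldots,f_n):V\to\CC^n$ be given by homogeneous basic invariants. It is a finite map whose fibres are the $W$-orbits. From $f_i(v)=f_i(cv)=\zeta^{d_i}f_i(v)$ we get $f_i(v)=0$ for $i<n$, so we may scale $f_n$ to arrange
$$f(v)=e:=(0,\ldots,0,1).$$

\begin{definition}[\cite{Armstrong}]
The set $NC^m(W)$ of {\em $m$-noncrossing partitions} consists of the tuples $\bw=(w_0,\ldots,w_m)$ with $w_0\cdots w_m=c$ and $\sum_j l_T(w_j)=n$. We put $\Fix(\bw)=\Fix(w_0)$.
\end{definition}

For $m=1$ the map $\bw\mapsto w_0$ identifies this set with $NC(W)=[1,c]$.

Now let $W$ be a Weyl group with highest root $\theta$, of height $h-1$. The {\em affine roots} are the functions $\alpha+j$ with $\alpha\in\Phi$ and $j\in\ZZ$. Their zero sets cut $V_{\mathbb R}$ into {\em alcoves}. Put $\alpha_0=1-\theta$, with reflection $s_0$. The fundamental alcove is $\alc=\{\alpha_0,\ldots,\alpha_n>0\}$, and an affine root is {\em positive} if it is positive on $\alc$. The group $\widetilde W=\langle s_0,\ldots,s_n\rangle=W\ltimes Q^\vee$ permutes the alcoves simply transitively. A {\em floor} of an alcove, or of a region below, is a wall that separates it from $\alc$.

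\begin{definition}[\cite{AthRef}]
The set $NN^m(W)$ of {\em $m$-nonnesting partitions} consists of the regions $R$ into which the hyperplanes $\alpha=j$, for $\alpha\in\Phi^+$ and $1\le j\le m$, cut the dominant chamber. We put
$$A(R)=\{\alpha\in\Phi^+:\ \alpha=m\text{ is a floor of }R\},\qquad \Fix(R)=\bigcap_{\alpha\in A(R)}\ker\alpha.$$
\end{definition}

For $m=1$ the map $R\mapsto A(R)$ identifies this set with the set $NN(W)$ of antichains \cite{Shi2}. The {\em type} of a partition $\pi$ of either kind is the $W$-orbit of $\Fix(\pi)$.

We need one result on regions. Its proof is case-free, and it is due to Shi \cite{Shi1,Shi2} for $m=1$ and to Athanasiadis \cite[\S\S3--4]{AthRef} in general.

\begin{theorem}\label{th:minimal}
Each $R\in NN^m(W)$ contains exactly one alcove all of whose floors have the form $\alpha=j$ with $\alpha\in\Phi^+$ and $1\le j\le m$. This {\em minimal alcove} has the same floors as $R$.
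\end{theorem}

\subsection{Parking functions}\label{ssec:parking}

For $g\in W$ and a partition $\pi$, write $[g,\pi]$ for the pair $(gW_{\Fix(\pi)},\pi)$. As $\pi$ runs over $NC^m(W)$ or $NN^m(W)$, these pairs form the sets $\Park\NC$ and $\Park\NN$ of {\em parking functions} \cite{ARR,RhFuss}. The group $W$ acts by left multiplication on $g$, and the orbits correspond to the partitions. On $\Park\NC$ there is a commuting action of $\ZZ/mh$, generated by
\begin{equation}\label{eq:rot}
\varrho\,[g,\bw]=[ga^{-1},(aw_0a^{-1},a,w_1,\ldots,w_{m-1})],\qquad a=cw_mc^{-1}.
\end{equation}

By an {\em hsop} we mean a $W$-equivariant polynomial map $\Theta:V\to V$, homogeneous of degree $p$, that vanishes only at $0$. The group $W\times\ZZ/mh$ acts on its set $V^\Theta$ of fixed points, with the generator of $\ZZ/mh$ acting as the scalar $\omega=\exp(2\pi\ii/mh)$. Consider the assertion that $V^\Theta$ has $p^n$ points and is isomorphic to $\Park\NC$ as a $W\times\ZZ/mh$-set. The {\em intermediate}, {\em generic strong} and {\em strong} conjectures of \cite{ARR,RhFuss,RhEv} make this assertion for some, for generic, and for every $\Theta$, respectively. The {\em weak} conjecture is the character formula that follows from any of them.

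\subsection{Split polynomial maps}\label{ssec:split}

Let $\mathcal P$ be the space of polynomial maps $V\to V$ of degree at most $p$. Call $F\in\mathcal P$ {\em split} if it has $p^n$ distinct isolated zeros. A zero is {\em simple} if the derivative of $F$ there is invertible.

\begin{lemma}\label{lem:bezout}
A map $F\in\mathcal P$ is split if and only if all its zeros are simple and its part of degree $p$ vanishes only at $0$. It then has exactly $p^n$ zeros. The split maps form a Zariski open subset of $\mathcal P$, over which their zeros form a covering space.
\end{lemma}

\begin{proof}
Homogenise the components of $F$ to degree $p$ and intersect the resulting hypersurfaces of $\mathbb P^n$. The multiplicities of the isolated points and the degrees of the other components add up to at most $p^n$, with equality when the intersection is finite \cite[Theorem 12.3]{Fulton}. This gives the first two statements. Having a zero in $\mathbb P^n$ which is at infinity or is not simple is a closed condition, since $\mathbb P^n$ is complete. The last assertion is the implicit function theorem.
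\end{proof}

\section{A type-preserving bijection for Weyl groups}\label{sec:bij}

\subsection{Statement of the central theorem}\label{ssec:theorem}

We define two maps in $\mathcal P$ and a family joining them. The claims implicit in the definitions are proved in \S\ref{ssec:NC} and \S\ref{ssec:NN}.

{\em The noncrossing map.} Let $J$ be the Jacobian matrix of $f$ in orthonormal coordinates of $V_{\mathbb R}$. The entries of $G=JJ^{\top}$ are invariant, so they are polynomials in $y=f(x)$. Put
$$G'=\partial G/\partial y_n,\qquad K=J^{\top}G'^{-1},\qquad U=JK=GG'^{-1},$$
and define
$$\Theta=hKU^me,\qquad F\NC(x)=\Theta(x)-x.$$

Each zero of $F\NC$ carries a label, defined as follows. Let $L$ be the open ray $\arg u=\pi/2m$ in $\CC$. Let $u_0=0$, let $u_1,\ldots,u_m$ be the solutions of $(-u)^m=1$ in clockwise order starting from $L$, and put $\Sigma=\{u_0,\ldots,u_m\}$. Take as base point the point of $L$ with $|u|=2$. The {\em tail} to $u_0$ runs along $L$. For $j\geq 1$, the tail to $u_j$ runs clockwise along $|u|=2$ and then radially inwards. The loop $\ell_j$ follows the tail to $u_j$, circles $u_j$ counterclockwise, and returns. These loops freely generate $\pi_1(\CC\setminus\Sigma)$, and $\ell_\infty=\ell_0\ell_1\cdots\ell_m$, read from left to right, is the counterclockwise circle $|u|=2$. If $x$ is a zero of $F\NC$ and $y=f(x)$, there is a unique holomorphic function $\gamma_y$ along $L$ with
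\begin{equation}\label{eq:curve}
f(\gamma_y(u))=y+ue,\qquad u^{-1/h}\gamma_y(u)\to v\quad\text{as }u\to\infty,
\end{equation}
where $u^{1/h}$ is the principal branch. Continuation along $\ell_j$ turns $\gamma_y$ into $w_j\gamma_y$ for some $w_j\in W$. The {\em label} of $x$, or of $y$, is $(w_0,\ldots,w_m)$.

{\em The nonnesting map.} Let $W$ be a Weyl group and put $\kappa=p/h=m+1/h$. Let $o\in\alc$ be the point where $\alpha_0,\ldots,\alpha_n$ all equal $1/h$. The {\em centre} of the alcove $w\alc$ is $wo$. Let $Z$ be the set of centres $z$ such that every affine root $a$ with $a(z)=\kappa$ is positive. It contains the centre $z_R$ of the minimal alcove of each $R\in NN^m(W)$. We define $F\NN$ to be the unique element of $\mathcal P$ which vanishes on $Z$ and whose part of degree $p$ is $W$-equivariant and fixes $v$.

{\em The family.} Let $\widetilde W$ act on $\CC[V]$ by $(w\varphi)(x)=\varphi(w^{-1}x)$. For an affine root $a$ put $\partial_a=a^{-1}(1-s_a)$, and for $k\in\CC$ and $0\le i\le n$ put $\TT_i^k=s_i+k\partial_{\alpha_i}$. These operators do not raise degrees, and
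\begin{equation}\label{eq:T}
\alpha_i(x)\,(\TT_i^k\varphi)(x)=k\,\varphi(x)+(\alpha_i(x)-k)\,\varphi(s_ix).
\end{equation}
The operators $\TT_1^k,\ldots,\TT_n^k$ satisfy the Coxeter relations of $W$; this is the polynomial representation of the graded Hecke algebra \cite[\S4]{Lusztig}. So they define an action $g\mapsto\TT_g^k$ of $W$, which we apply componentwise to maps $V\to V$. Set
$$\Pi_kF=\frac1{|W|}\sum_{g\in W}g\circ(\TT_g^kF).$$
This is a projection of $\mathcal P$ onto the {\em $k$-equivariant} maps, those with $\TT_i^kF=s_i\circ F$ for $1\le i\le n$. For $k=0$ this is ordinary equivariance. Finally let
$$F_t=\Pi_{t\kappa}\bigl((1-t)F\NC+tF\NN\bigr),\qquad t\in\CC.$$

\begin{theorem}\label{th:main}
Let $W$ be an irreducible Weyl group and $m\ge1$. The maps $F_0=F\NC$ and $F_1=F\NN$ are split, and so is $F_t$ for all but finitely many $t$. Let $t$ move from $1$ to $0$ along the real axis, passing just above any exceptional values. For $R\in NN^m(W)$, follow the zero $z_R$ of $F_1$ to a zero of $F_0$, and let $\Psi(R)$ be the label of the latter. Then
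$$\Psi:NN^m(W)\longrightarrow NC^m(W)$$
is a type-preserving bijection. Following all the zeros gives a $W$-equivariant bijection $\Park\NN\to\Park\NC$ which induces $\Psi$ on orbits.
\end{theorem}

\begin{example}
Let $W=A_2$ act on $\{x_1+x_2+x_3=0\}$, with $\alpha_i=x_i-x_{i+1}$, $m=1$, $c=(1\,2\,3)$ and $v=-\ii(\zeta,1,\zeta^{-1})$. Write $P_j=\sum x_i^j$ and $k=4t/3$. Then
$$3\ii\,F_t=\bigl(P_3-3\ii(1-t)\bigr)\,\Pi_k(x)+\bigl((1+\tfrac t2)P_2-\tfrac t3\bigr)\,\Pi_k\bigl((x_i^2-\tfrac13P_2)_i\bigr).$$
The point $(\tau+k/2,\tau-k/2,-2\tau)$ is a zero whenever
$$27(4+t)\tau^3-t(3+16t-4t^2)\tau+27\ii(1-t)=0.$$
For $0\le t\le1$ one root of this cubic lies on the imaginary axis and one lies on each side of it. The antichains of size one are therefore matched as follows.
$$\begin{array}{c|c|c|c}
A(R)&\tau\text{ at }t=1&4^{1/3}\tau\text{ at }t=0&w_0\\\hline
\{\alpha_1\}&1/3&\exp(-\pi\ii/6)&(1\,2)\\
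\{\alpha_1+\alpha_2\}&0&\ii&(1\,3)\\
\{\alpha_2\}&-1/3&\exp(-5\pi\ii/6)&(2\,3)
\end{array}$$
The antichains $\emptyset$ and $\{\alpha_1,\alpha_2\}$ go to $1$ and $c$.
\end{example}

We find the zeros of $F\NC$ in \S\ref{ssec:NC} and apply the result to the parking conjectures in \S\ref{ssec:conj}. We treat $F\NN$ in \S\ref{ssec:NN} and prove the theorem in \S\ref{ssec:proof}.

\subsection{The noncrossing side}\label{ssec:NC}

Here and in \S\ref{ssec:conj}, $W$ need not be crystallographic. The matrix $G'$ is due to Saito \cite{Saito}. Up to conventions, $U$ is multiplication by the Euler field in Dubrovin's Frobenius structure on $V/W$ \cite{Dubrovin}, and its spectrum is the Lyashko--Looijenga map, which Bessis \cite{BessisKpi} and Douvropoulos \cite{Douv} have applied to noncrossing partitions. We prove what we need directly.

\begin{lemma}\label{lem:U}
The matrices $K$ and $U$ have polynomial entries, and:
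\begin{enumerate}
\item $U(0)=0$ and $U(y+ue)=U(y)+u$.
\item $U(f(x))$ has rank $\dim X(x)$ and has the same kernel as $K(x)$.
\item $KU^je$ is $W$-equivariant and homogeneous of degree $jh+1$, and $hK(x)e=x$.
\item On a dense open subset of $\CC^n$ the eigenvalues $\lambda$ of $U$ are distinct, and there $d\lambda(\psi(U)e)=\psi(\lambda)$ for every polynomial $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entry $G_{ij}$ has degree $d_i+d_j-2<2h$ in $x$. So $G'$ does not involve $y_n$, and $G(y+ue)=G(y)+uG'(y)$. The determinant of $G$ is a nonzero multiple of $\prod_{\alpha>0}\alpha^2$, of degree $nh$. Hence $\det G'$, its coefficient of $y_n^n$, is a constant. This constant is nonzero: $G(0)=0$, so $G'(0)=G(e)$, which is invertible because $v$ is regular. This proves polynomiality and (1).

The image of $J(x)^{\top}$ consists of the gradients at $x$ of invariants, and these lie in $X(x)$. Conversely, take a polynomial with gradient $\xi\in X(x)$ at $x$ and gradient $0$ on the rest of the orbit of $x$. Its average over $W$ has a nonzero multiple of $\xi$ as its gradient at $x$. Thus $J(x)^{\top}$ and $K(x)$ have image $X(x)$, and $\ker J(x)=X(x)^\perp$. These two spaces meet trivially because $X(x)$ is defined over $\mathbb R$. This gives (2).

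The columns of $K$ are equivariant. The entries $K_{ij}$ and $U_{ij}$ have degrees $h+1-d_j$ and $h+d_i-d_j$, which gives the degree in (3). In particular $Ke$ is linear and equivariant, hence scalar. The scalar is $1/h$, since $J(v)K(v)e=U(e)e=e$ and $J(v)v=he$.

For (4), an invariant divisible by a root $\alpha$ is divisible by $\alpha^2$, so $\det U$ is squarefree in $\CC[y]$. It is monic in $y_n$, so by (1) the eigenvalues are generically distinct. Near such a point $y$, extend an eigenvalue $\lambda$ in the direction $e$ by $\lambda(y+ue)=\lambda(y)+u$. Then $d\lambda(e)=1$, and $d\lambda$ is the same at $y$ as at $y'=y-\lambda(y)e$. Write $y'=f(x')$. By (2), $X(x')$ is a hyperplane. The function $\lambda\circ f$ vanishes on it near $x'$, and it contains the columns of $K(x')$. Therefore $d\lambda\circ U(y')=0$, that is, $d\lambda\circ U(y)=\lambda(y)\,d\lambda$. This gives (4).
\end{proof}

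Let $Y$ be the set of $y\in\CC^n$ such that all eigenvalues of $U(y)$ lie in $-\Sigma$. For $y\in Y$ and $u\notin\Sigma$ we have $\det U(y+ue)\ne0$, and over the set $\det U\ne0$ the map $f$ is a Galois covering with group $W$. Let $f_v^{-1}$ be the local inverse of $f$ at $v$, and put $s=u^{1/h}$. For large $u$ the unique solution of \eqref{eq:curve} is
\begin{equation}\label{eq:asymp}
\gamma_y(u)=s\,f_v^{-1}\bigl(e+(y_is^{-d_i})_i\bigr)=sv+O(s^{-1}).
\end{equation}
It continues along every path in $\CC\setminus\Sigma$, so each $y\in Y$ has a label.

The next proposition is a form of Bessis's trivialisation theorem \cite[\S7]{BessisKpi}. His proof compares the degree of the Lyashko--Looijenga map with the number of maximal chains of $NC(W)$. The proof below needs no such count.

\begin{proposition}\label{prop:label}
Labelling is a bijection $Y\to NC^m(W)$. If $y\in Y$ has label $\bw$, then $U(y)$ is diagonalisable, and the limit $x_\bw$ of $\gamma_y$ at $0$ along $L$ satisfies $f(x_\bw)=y$ and $X(x_\bw)=\Fix(w_0)$.
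\end{proposition}

\begin{proof}
Continuation along $\ell_\infty$ replaces $s$ by $\zeta s$, and hence $\gamma_y$ by $c\gamma_y$. So $w_0\cdots w_m=c$. Since $f$ is finite, $\gamma_y$ is bounded near $u_j$, and is thus a holomorphic function of a root of $u-u_j$. It therefore has a limit $x_j$ along the tail to $u_j$, and $w_jx_j=x_j$. By Lemma~\ref{lem:U},
\begin{equation}\label{eq:ineq}
l_T(w_j)=\codim\Fix(w_j)\le\codim X(x_j)=\dim\ker(U(y)+u_j).
\end{equation}
Summed over $j$, the left side is at least $l_T(c)=n$ and the right side is at most $n$. So equality holds everywhere, which proves everything except bijectivity.

We use the following observation twice. Let $\gamma$ be a multivalued holomorphic map $\CC\setminus\Sigma\to V$ with monodromy in $W$, bounded near $\Sigma$. Then $f\circ\gamma$ is single-valued and extends to an entire map. If moreover $\gamma\to0$ at infinity, Liouville's theorem gives $f\circ\gamma=0$, and so $\gamma=0$.

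If $y$ and $y'$ have the same label, then $\gamma_y-\gamma_{y'}$ has monodromy in $W$, and it tends to $0$ at infinity by \eqref{eq:asymp}. So it vanishes, and $y=y'$.

Now let $\bw\in NC^m(W)$. Form the flat bundle on $\CC\setminus\Sigma$ whose sections are the $V$-valued functions with monodromy $w_j$ along $\ell_j$. Let $\mathcal E$ be the sheaf on $\mathbb P^1$ of its holomorphic sections which are bounded near the punctures $\Sigma\cup\{\infty\}$. Let $\sigma$ be a coordinate at a puncture, and let the local monodromy $g$ have eigenvectors $v_i$ and eigenvalues $\exp(2\pi\ii a_i)$ with $0\le a_i<1$. Then the $\sigma^{a_i}v_i$ form a local basis of $\mathcal E$, so $\mathcal E$ is a vector bundle of rank $n$. Since $g$ is real, $2\sum a_i=\codim\Fix(g)$. The squared determinant thus identifies $(\det\mathcal E)^{\otimes2}$ with the ideal sheaf of a divisor of degree $\sum l_T(w_j)+l_T(c)=2n$. Hence $\deg\mathcal E=-n$.

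At infinity $\sigma=1/u$ and $g=c^{-1}$. All $a_i$ are positive there, and one basis element is $\sigma^{1-1/h}v$. Replacing it by $\sigma^{-1/h}v$ enlarges $\mathcal E$ to a bundle of degree $1-n$ and rank $n$. By Riemann--Roch this bundle has a nonzero global section $\gamma$, and $\gamma=\mu u^{1/h}v+o(1)$ at infinity for some constant $\mu$. The observation shows that $\mu\ne0$, so we may take $\mu=1$. Then $f(\gamma(u))-ue$ is entire and $o(|u|)$, so it is a constant $y$. The inequalities \eqref{eq:ineq} hold for $\gamma$ as before, and their left sides sum to $n$. Hence $U(y)$ has no eigenvalues other than the $-u_j$. So $y\in Y$ and $\gamma=\gamma_y$, and $y$ has label $\bw$.
\end{proof}

\begin{theorem}\label{th:NC}
The map $\Theta$ is an hsop and $F\NC$ is split. The map $[g,\bw]\mapsto gx_\bw$ is a $W$-equivariant bijection from $\Park\NC$ to the set of zeros of $F\NC$.
\end{theorem}

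\begin{proof}
Let $\psi$ be a polynomial. By Lemma~\ref{lem:U}(4) and density, the derivative of $\tr U^j$ along the vector field $\psi(U)e$ is $j\tr(U^{j-1}\psi(U))$. At a point where $\psi(U)e=0$, the eigenvalues therefore satisfy $\sum_i\lambda_i^{j-1}\psi(\lambda_i)=0$ for all $j\ge1$. This forces every $\lambda_i$ to be a root of $\psi$.

If $\Theta(x)=0$, then $U^{m+1}e=0$ at $f(x)$, so all eigenvalues vanish. Thus $f(x)\in Y$. By diagonalisability $U(f(x))=0$, and Lemma~\ref{lem:U}(2) gives $x=0$. So $\Theta$ is an hsop.

From now on let $\psi(\lambda)=\lambda^{m+1}-\lambda$, whose set of roots is $-\Sigma$. We have $F\NC=hK(U^m-1)e$, which vanishes exactly where $\psi(U)e$ does, by Lemma~\ref{lem:U}(2). By the first paragraph and diagonalisability, this locus is $f^{-1}(Y)$. The bijection now follows from Proposition~\ref{prop:label}.

By Lemma~\ref{lem:bezout} it remains to show that each zero $x$ is simple. View $F\NC$ as a derivation $\xi$ of the germs of functions at $x$; it projects under $f$ to $h\psi(U)e$. Each root $a$ of $\psi$ is simple, so there is a local coordinate $\tau_a$ vanishing at $a$ with $\psi\tau_a'=\psi'(a)\tau_a$. Let $n_a$ be the multiplicity of $a$ as an eigenvalue of $U(f(x))$. Define $n$ holomorphic germs at $x$ by
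$$P_{a,j}=\sum_\lambda\tau_a(\lambda)^j\qquad(1\le j\le n_a),$$
where $\lambda$ runs over the $n_a$ eigenvalues of $U$ near $a$. Lemma~\ref{lem:U}(4) gives
$$\xi P_{a,j}=hj\psi'(a)P_{a,j}.$$
The common zeros of the $P_{a,j}$ lie in the finite set $f^{-1}(Y)$. So these germs generate an ideal of finite codimension, and their Jacobian determinant is not identically zero.

By the Poincar\'e--Dulac theorem \cite[\S4]{IY}, there are formal coordinates $\sigma_i$ at $x$ in which $\xi=\sum\mu_i\sigma_i\,\partial/\partial\sigma_i+\xi'$, where the two terms commute and $\xi'$ has nilpotent linear part. The $\mu_i$ are the eigenvalues of the derivative of $F\NC$ at $x$. Modulo each power of the maximal ideal this is the Jordan decomposition of $\xi$, so $\xi'$ kills the eigenvectors $P_{a,j}$. As their Jacobian determinant is nonzero, $\xi'=0$. The ideal $(\mu_1\sigma_1,\ldots,\mu_n\sigma_n)$ then contains each $\xi P_{a,j}$, hence each $P_{a,j}$, and so has finite codimension. Thus no $\mu_i$ is zero.
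\end{proof}

\subsection{The parking conjectures}\label{ssec:conj}

\begin{theorem}\label{th:park}
Let $W$ be an irreducible finite real reflection group and $m\ge1$. Among the equivariant homogeneous maps of degree $p$, the hsops with $p^n$ fixed points form a nonempty Zariski open set. For each of them the set of fixed points is isomorphic to $\Park\NC$ as a $W\times\ZZ/mh$-set. Thus the weak, intermediate and generic strong conjectures hold.
\end{theorem}

\begin{proof}
The first statement follows from Lemma~\ref{lem:bezout} and Theorem~\ref{th:NC}.

We compute the action of $\omega$ for our map $\Theta$. Let $y\in Y$ have label $\bw$. Continue $\gamma_y$ along the clockwise arc $\delta$ of $|u|=2$ of angle $2\pi/m$, and put $\gamma'(u)=\omega\gamma_y(\omega^{-h}u)$. Then $\gamma'$ satisfies \eqref{eq:curve} for $y'=f(\omega x_\bw)$. Rotate the loops $\ell_j$ by $\omega^{-h}$ and join them to the base point by $\delta$. For $1\le j<m$ the loop $\ell_j$ becomes $\ell_{j+1}$, and $\ell_m$ becomes $\ell_\infty^{-1}\ell_1\ell_\infty$. The tail to $0$ is swept across $u_1$, so it becomes $\ell_1^{-1}$ followed by the old tail. Hence the label $\bw'$ of $y'$ satisfies
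$$\bw'=(w_1^{-1}w_0w_1,w_2,\ldots,w_m,c^{-1}w_1c),\qquad x_{\bw'}=\omega w_1^{-1}x_\bw.$$
So $\omega$ acts by $[g,\bw]\mapsto[gw_1,\bw']$, which is the inverse of \eqref{eq:rot}. Complex conjugation commutes with $W$, inverts $\omega$, and carries $V^\Theta$ to the fixed set of the conjugate hsop. On that set $\omega$ acts as $\varrho$.

To pass to the other hsops we argue as Rhoades does in \cite{RhEv}. The open set in question is connected, and the fixed points form a covering of it on which $W\times\ZZ/mh$ acts continuously. So all fibres are isomorphic.
\end{proof}

\begin{example}\label{ex:strong}
The strong conjecture fails for $W=B_3$ and $m=1$. Put $r=x_1^2+x_2^2+x_3^2$ and
$$\theta_i=\tfrac14\,x_i\,(x_i^2-2r)^2(3x_i^2+r),\qquad i=1,2,3.$$
This map is equivariant of degree $7=h+1$. At a zero, suppose that $j$ of the $x_i^2$ equal $2r$, that $l$ others equal $-r/3$, and that the rest vanish. Then $r=(2j-l/3)r$. No $j,l\geq0$ with $j+l\le3$ satisfy $2j-l/3=1$, so $r=0$ and $x=0$. Thus the map is an hsop. It fixes $(1,0,0)$, where $\theta_2-x_2$ has zero differential. By Lemma~\ref{lem:bezout} it has fewer than $7^3$ fixed points.
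\end{example}

\subsection{The nonnesting side}\label{ssec:NN}

Let $W$ be a Weyl group again. For a finite set $E\subset V$, a point $x\in E$ and $1\le i\le n$, put
\begin{equation}\label{eq:star}
s_i*x=\begin{cases}s_ix&\text{if }s_ix\in E,\\ x&\text{otherwise.}\end{cases}
\end{equation}
The facts in the next lemma go back to Shi \cite{Shi1}, Sommers \cite{Sommers} and Athanasiadis \cite{AthRef}. We include case-free proofs in our notation.

\begin{lemma}\label{lem:Z}
\leavevmode
\begin{enumerate}
\item $|Z|=p^n$.
\item For $z\in Z$ and $0\le i\le n$, we have $s_iz\in Z$ if and only if $\alpha_i(z)\ne\kappa$.
\item The dominant points of $Z$ are the $z_R$, and $A(R)=\{\alpha\in\Phi:\alpha(z_R)=\kappa\}$.
\item $A(R)$ is a simple system for $\Phi\cap\spn A(R)$.
\item $Z$ consists of the points $gz_R$ with $gA(R)\subseteq\Phi^+$. The map $gz_R\mapsto[g,R]$ is a bijection $Z\to\Park\NN$ which carries $s_i*$ to the action of $s_i$.
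\end{enumerate}
\end{lemma}

\begin{proof}
By considering heights, the only affine roots equal to $1/h$ at $o$ are $\alpha_0,\ldots,\alpha_n$. So the affine roots equal to $\kappa$ at the centre $wo$ are the $n+1$ functions $w\alpha_i+m$. In particular $w^{-1}o\in Z$ if and only if $w\alc$ lies in the simplex $\{\alpha_0,\ldots,\alpha_n>-m\}$. This simplex is tiled by alcoves and is the dilation of $\alc$ about $o$ by the factor $p$, which gives (1).

Part (2) holds because $\alpha_i$ is the only positive affine root that $s_i$ makes negative.

If $w\alc$ is dominant, the negative roots among the $w\alpha_i$ are the functions $\alpha-j$ for which $\alpha=j$ is a floor, with $\alpha\in\Phi^+$. The root $\alpha-j+m$ is positive if and only if $j\le m$. Now (3) follows from Theorem~\ref{th:minimal}.

For (4), write $A=A(R)$. No difference of two elements of $A$ is a root, because $z_R$ is regular. So these positive roots have pairwise nonpositive inner products. They are therefore independent and form a simple system for a root subsystem. The sum $\eta$ of the positive coroots of that subsystem satisfies $\alpha(\eta)=2$ for $\alpha\in A$. Let $\Delta\subseteq\Phi^+$ be the simple system of $\Phi\cap\spn A$. For $\beta\in\Delta$, the number $\beta(z_R)=\frac\kappa2\beta(\eta)$ is a positive integer multiple of $\kappa/2$. Let $B$ be the set of $\beta\in\Delta$ for which it equals $\kappa/2$. Each element of $A$ lies in $\Delta\setminus B$ or is the sum of two elements of $B$ adjacent in the Dynkin diagram. That diagram is a forest, so $B\ne\emptyset$ would give $|A|<|\Delta|$, whereas both sets are bases of $\spn A$. Hence $B=\emptyset$ and $A=\Delta$.

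The group $W$ preserves the sign of every affine root with nonzero constant term. So for a dominant centre $z$, we have $gz\in Z$ exactly when $z\in Z$ and $g$ keeps $\{\alpha\in\Phi:\alpha(z)=\kappa\}$ positive. By (4), each coset of $W_{\Fix(R)}$ contains exactly one $g$ with $gA(R)\subseteq\Phi^+$. This gives the bijection in (5). If $\alpha_i\notin gA(R)$, then $s_i*gz_R=s_igz_R$. Otherwise $s_i*gz_R=gz_R$, and also $[s_ig,R]=[g,R]$.
\end{proof}

The functions on $Z$ form a well-known module for the trigonometric Cherednik algebra \cite{Cherednik,OY}, and the graded character computed below is that of its rational analogue \cite{BEG,Gordon}. We give a direct proof, which does not use the representation theory of these algebras.

\begin{theorem}\label{th:NN}
There is a unique $F\NN\in\mathcal P$ which vanishes on $Z$ and whose part of degree $p$ is $W$-equivariant and fixes $v$. It is $\kappa$-equivariant and split, and its set of zeros is $Z$.
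\end{theorem}

\begin{proof}
Write $S=\CC[V]$ and $\TT_i=\TT_i^\kappa$. Let $I\subset S$ be the ideal of $Z$, and let $\bar I$ be the ideal spanned by the top-degree forms of its elements. By \eqref{eq:T} and Lemma~\ref{lem:Z}(2), $I$ is stable under $\TT_0,\ldots,\TT_n$. For $i\ge1$, $\TT_i$ acts on top-degree forms as $s_i$. So $\bar I$ is $W$-stable, and $S/\bar I$ with the usual action has the same character $\chi$ as $S/I$ with the action of $\TT_1,\ldots,\TT_n$.

{\em Step 1: $\chi(w)=1$ whenever $\Fix(w)=0$.}
The module $S/I$ is the direct sum, over $R$, of the spaces of functions on $\{gz_R:gA(R)\subseteq\Phi^+\}$. Fix $R$ and a point $x$ with $X(x)=\Fix(R)$, and replace $z_R$ by $z_R+rx$ with $r\in\CC$. For $r=0$, and for all but finitely many other $r$, this point is regular. Then \eqref{eq:T} still defines a representation of $W$ on functions on the corresponding set, with matrices rational in $r$. The coefficient $\kappa/\alpha_i(g(z_R+rx))$ equals $1$ if $\alpha_i\in gA(R)$. Otherwise the simple root $\alpha_i$ is not in $\spn gA(R)$, by Lemma~\ref{lem:Z}(4), and the coefficient tends to $0$ as $r\to\infty$. The limit is thus the permutation representation on $W/W_{\Fix(R)}$. Characters are constant in a connected family, so $\chi$ is the permutation character of $\Park\NN$. If $\Fix(w)=0$, then $w$ fixes $[g,R]$ exactly when $\Fix(R)=0$. By Lemma~\ref{lem:Z}(4) the only such region is $\{\alpha_1,\ldots,\alpha_n>m\}$.

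{\em Step 2: $\bar I$ is stable under the Dunkl operators}
$$D_\nu=\frac{\partial}{\partial\nu}-\kappa\sum_{\alpha>0}\alpha(\nu)\,\partial_\alpha,\qquad\nu\in V.$$
By linearity we may take $\nu\in Q^\vee$. Let $t_\nu=s_{i_1}\cdots s_{i_l}$ be a reduced word for translation by $\nu$, and put $a_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. The $a_j$ are the affine roots that are positive on $\alc$ and negative on $\alc+\nu$. For each $\alpha\in\Phi$ with $\alpha(\nu)>0$, exactly $\alpha(\nu)$ of them have linear part $-\alpha$, and there are no others. Since $\TT_i=(1-\kappa\partial_{\alpha_i})s_i$, we have
$$\TT_{i_1}\cdots\TT_{i_l}=(1-\kappa\partial_{a_1})\cdots(1-\kappa\partial_{a_l})\,t_\nu.$$
Let $\varphi\in I$ have degree $d$ and top form $\bar\varphi$. Then $\varphi-\TT_{i_1}\cdots\TT_{i_l}\varphi$ lies in $I$ and has degree at most $d-1$, and its part of degree $d-1$ is $D_\nu\bar\varphi$.

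{\em Step 3: the graded character of $S/\bar I$.}
We use a homotopy formula of Dunkl, de Jeu and Opdam \cite{DJO}. On the polynomial differential forms $S\otimes\bigwedge V^*$, let $\iota$ be contraction with the Euler field, and put
$$d_\kappa=d-\kappa\sum_{\alpha>0}\partial_\alpha\otimes(d\alpha\wedge{}),\qquad\Omega=\sum_{\alpha>0}(1-s_\alpha),$$
where $W$ acts diagonally. In coordinates consisting of $\alpha$ and $n-1$ linear forms fixed by $s_\alpha$, one checks that the anticommutator of $\partial_\alpha\otimes(d\alpha\wedge{})$ with $\iota$ is $1-s_\alpha$. So in total degree $j$,
$$d_\kappa\iota+\iota d_\kappa=j-\kappa\Omega.$$
By Step 2 this identity descends to $(S/\bar I)\otimes\bigwedge V^*$. Hence $\kappa\Omega$ acts as $j$ on the homology of $\iota$ in total degree $j$. Let $b_j$ be the alternating sum of the characters of these homology groups. If $\chi(w;q)$ is the graded character of $S/\bar I$, then
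$$\chi(w;q)\det(1-qw)=\sum_jb_j(w)q^j.$$
Setting $q=1$ and using Step 1 gives $\sum_jb_j(w)=\det(1-w)$, the character of $\sum_i(-1)^i\bigwedge^iV^*$. Now $\Omega$ acts on $V^*$ as the scalar $2|\Phi^+|/n=h$, and each $1-s_\alpha$ acts on $\bigwedge V^*$ as a derivation. So $\kappa\Omega$ acts on $\bigwedge^iV^*$ as $ip$. Sorting the irreducible constituents by the eigenvalue of $\kappa\Omega$ determines each $b_j$, and yields
$$\chi(w;q)=\frac{\det(1-q^pw)}{\det(1-qw)}.$$
It follows that $\bar I$ is zero in degrees below $p$ and is a copy of $V^*$ in degree $p$.

Let $I_{\le p}$ be the space of elements of $I$ of degree at most $p$. Taking parts of degree $p$ is then an isomorphism $I_{\le p}\to\bar I_p$ which carries $\TT_i$ to $s_i$ for $i\geq1$. By Schur's lemma there is, up to a scalar, exactly one nonzero $F\in\mathcal P$ which vanishes on $Z$ and has equivariant part $\bar F$ of degree $p$. It is $\kappa$-equivariant, and its components span $I_{\le p}$.

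{\em Step 4: each $z\in Z$ is an isolated zero of $F$.}
The space $I_{\le p}$ is stable under $\TT_0,\ldots,\TT_n$. So by \eqref{eq:T}, if $F(x)=0$ and $\alpha_i(x)\ne\kappa$, then $F(s_ix)=0$, for $0\le i\le n$. Suppose that $x\ne z$ is a zero with $|\alpha(x-z)|<1/h$ for all $\alpha\in\Phi$. Let $B$ be the set of affine roots equal to $\kappa$ at $x$. Affine roots take values in $\frac1h\ZZ$ at $z$, so $B$ is among the $n+1$ affine roots equal to $\kappa$ at $z$. Any $n$ of those have independent linear parts. As $x\ne z$, we get $|B|<n$, and the linear parts of $B$ are independent.

Take any $\nu\in Q^\vee$ on which these linear parts are all positive, and use the notation of Step 2. The linear part of each $a_j$ is negative on $\nu$, so $a_j\notin B$. This says that $\alpha_{i_j}(s_{i_{j-1}}\cdots s_{i_1}x)\ne\kappa$. By induction on $j$, the point $s_{i_l}\cdots s_{i_1}x=x-\nu$ is a zero of $F$. The lattice points of a nonempty open cone are Zariski dense, so $F=0$, a contradiction.

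Since $|Z|=p^n$, the map $F$ is split. By Lemma~\ref{lem:bezout} it has no other zeros, and $\bar F(v)\ne0$. Finally $c\bar F(v)=\bar F(\zeta v)=\zeta\bar F(v)$, so $\bar F(v)$ is a multiple of $v$. Exactly one scalar multiple of $F$ therefore has $\bar F(v)=v$.
\end{proof}

\subsection{Proof of the central theorem}\label{ssec:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The map $F\NC$ is $0$-equivariant and $F\NN$ is $\kappa$-equivariant, so $F_0=F\NC$ and $F_1=F\NN$. Both are split, by Theorems~\ref{th:NC} and~\ref{th:NN}. As $F_t$ is polynomial in $t$, Lemma~\ref{lem:bezout} shows that it is split outside a finite set, and that its zero sets $Z_t$ form a covering of the complement. Lifting our path gives a bijection $Z_1\to Z_0$.

We claim that for $1\le i\le n$ the operation $s_i*$, defined on each $Z_t$ by \eqref{eq:star}, is continuous on this covering. Since $F_t$ is $t\kappa$-equivariant, \eqref{eq:T} gives
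\begin{equation}\label{eq:move}
x\in Z_t\ \text{ and }\ \alpha_i(x)\ne t\kappa\quad\Longrightarrow\quad s_ix\in Z_t.
\end{equation}
Let $x(t)$ be a local section near $t_0$. There are three possibilities.

If $s_ix(t_0)\notin Z_{t_0}$, then $s_ix(t)\notin Z_t$ for nearby $t$, so $s_i*x(t)=x(t)$.

If $s_ix(t_0)=x(t_0)$, then for nearby $t$ the point $s_ix(t)$ is close to $x(t_0)$, and the only point of $Z_t$ close to $x(t_0)$ is $x(t)$. So $s_ix(t)$ either equals $x(t)$ or is not in $Z_t$. Either way $s_i*x(t)=x(t)$.

Otherwise $s_ix(t_0)=x'(t_0)$ for a different local section $x'$. The numbers $\alpha_i(x(t_0))$ and $\alpha_i(x'(t_0))$ are nonzero and opposite, so one of them differs from $t_0\kappa$. Applying \eqref{eq:move} to that section shows that its reflection lies in $Z_t$ for nearby $t$, and must then be the other section. So $s_i*x(t)=x'(t)$.

This proves the claim. Hence the bijection $Z_1\to Z_0$ commutes with every $s_i*$. On $Z_1=Z$ these operations give the action of $W$ on $\Park\NN$, by Lemma~\ref{lem:Z}(5). The set $Z_0$ is $W$-stable, so there they give the action on $\Park\NC$, by Theorem~\ref{th:NC}. We have thus obtained a $W$-equivariant bijection $\Park\NN\to\Park\NC$, and the bijection it induces on orbits is $\Psi$.

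If $[1,R]$ is sent to $[g,\bw]$, their stabilisers agree, so $W_{\Fix(R)}=gW_{\Fix(\bw)}g^{-1}$. Taking fixed spaces gives $\Fix(R)=g\Fix(\bw)$. Thus $R$ and $\Psi(R)=\bw$ have the same type.
\end{proof}

For $m=1$ one more statistic can be preserved at no cost. The {\em support} of an antichain, or of a group element, is the smallest set $\Gamma$ of simple roots such that it lies in the root system, respectively the subgroup $W_\Gamma$, generated by $\Gamma$.

\begin{corollary}
Let $c$ be a product of the simple reflections in some order. There is a case-free bijection $NN(W)\to NC(W)$ preserving both type and support.
\end{corollary}

\begin{proof}
The partitions with support contained in $\Gamma$ form $NN(W_\Gamma)$ and $NC(W_\Gamma)$, the latter taken for the corresponding subword of $c$. Theorem~\ref{th:main}, applied to the factors of $W_\Gamma$, gives a bijection $\Psi_\Gamma$ between them that preserves type in $W$. Suppose the desired bijection $\Psi'$ is defined on supports strictly contained in $\Gamma$. To an antichain of support $\Gamma$ apply $\Psi_\Gamma$, and then apply $\Psi_\Gamma\Psi'^{-1}$ for as long as the result has smaller support. As in the involution principle \cite{GM}, injectivity and finiteness show that this terminates and matches the partitions of support $\Gamma$ bijectively. Every step preserves type.
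\end{proof}

\end{document}
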